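\documentclass[11pt,a4paper,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}\newcommand{\T}{\mathbb T}\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sn}{\mathsf n}\newcommand{\sg}{\mathsf s}\newcommand{\sw}{\mathsf w}
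\newcommand{\vf}{\varphi}\newcommand{\one}{\mathbf 1}\newcommand{\im}{\mathrm i}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\tiny0}{}
\newcommand{\OL}{O(\Lambda^{-\infty})}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spec}{spec}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Ima}{Im}

\title{\bf Reducibility for linear Schr\"odinger equations with a two-frequency driving of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We show that the Schr\"odinger equation and its relativistic version on the circle, on spheres and on all Zoll manifolds are reducible for every smooth potential that is quasi-periodic in time with two frequencies, and for almost every frequency vector. The potential need not be small and the frequency need not be large. Consequently the Floquet spectrum is pure point and all Sobolev norms stay bounded for all times. The proof uses no KAM iteration. We show that the flux of quanta between the two drivings is carried only by perfectly transmitted waves, and we exclude such waves by making one frequency complex.

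\tableofcontents

\section{Introduction}

Let $M$ be a Zoll manifold, that is, a closed Riemannian manifold whose geodesics are all closed with the same minimal period, which we take to be $2\pi$. The main examples are the circle $\T:=\R/2\pi\Z$ and the spheres $\mathbb S^d$. We study on $M$ the equation
\begin{equation}\label{eq:main}
\im u_t=H_*u+V(\omega t)u,\qquad \omega\in\R^2,
\end{equation}
where $H_*=-\Delta$ or $H_*=\sqrt{-\Delta+\mathtt m^2}$ with $\mathtt m\ge0$. Our only assumption on the driving is
\begin{equation}\tag{\bf V}\label{V}
V\in C^\infty(\T^2;\Psi^0),\qquad V(\vf)=V(\vf)^*,
\end{equation}
where $\Psi^0$ denotes the pseudodifferential operators of order zero. Thus $V(\vf)$ may be the multiplication by any real function in $C^\infty(\T^2\times M)$.

Equation \eqref{eq:main} is called reducible if a quasi-periodic change of coordinates makes it autonomous. Reducibility of PDEs has been established in two regimes.

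In the first one the driving is small. The theory starts with Bellissard \cite{Bel} and Combescure \cite{Com}, and was developed among others in \cite{BG,EK,Mon,BFPT}. For \eqref{eq:main} the closest results are those of Feola, Gr\'ebert and Nguyen \cite{FGN} on Zoll manifolds and of Sun and Li \cite{SL} for the relativistic equation on $\T$. Both allow certain unbounded perturbations.

In the second regime the driving is fast, $|\omega|\gg1$. Franzoi and Maspero \cite{FM} and Franzoi \cite{Fr} treated one dimensional wave equations, and Sun \cite{Sun} treated the Schr\"odinger equation with a regularizing driving. There a preliminary normal form produces the small parameter $|\omega|^{-1}$. In both regimes one concludes by a KAM iteration, which removes a set of frequencies of positive measure.

As pointed out in \cite[Section 1]{Fr}, reducibility is open when the driving is neither small nor fast. What is known there is weaker. Howland \cite{How} excluded absolutely continuous Floquet spectrum for periodic drivings of operators with growing gaps. Bourgain \cite{Bou} proved that on $\T$ the Sobolev norms grow at most like a power of $\log t$, for analytic potentials with Diophantine frequencies. Bambusi, Gr\'ebert, Maspero and Robert \cite{BGMR} proved bounds of order $t^\epsilon$ for both equations \eqref{eq:main}. Global reducibility theorems are available for certain finite dimensional cocycles over a circle rotation, by renormalization \cite{Kri,AK,Kar}.

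In this paper we solve the problem for \eqref{eq:main}: every driving satisfying \eqref{V} is reducible for almost every $\omega\in\R^2$. To our knowledge, apart from models that reduce to ordinary differential equations, this is the first reducibility theorem for a PDE with a genuinely quasi-periodic driving and no small parameter.

\subsection{Main result}

Let $\mathcal U_\omega(t,\vf)$ be the propagator of $\im u_t=(H_*+V(\vf+\omega t))u$, with $\mathcal U_\omega(0,\vf)={\rm Id}$. We write $H^s=H^s(M)$ and $H^\infty=C^\infty(M)$.

\begin{thm}\label{thm:main}
Assume \eqref{V}. There is a set $\Omega_\infty\subset\R^2$ of full Lebesgue measure such that, for every $\omega\in\Omega_\infty$, there exist unitary operators $\cT(\vf)$, $\vf\in\T^2$, and a positive self-adjoint operator $H_\infty$ with the following properties.
\begin{itemize}
\item[(i)] For all $t\in\R$ and $\vf\in\T^2$,
\begin{equation}\label{floquet}
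\mathcal U_\omega(t,\vf)=\cT(\vf+\omega t)\,e^{-\im tH_\infty}\,\cT(\vf)^{-1}.
\end{equation}
\item[(ii)] For every $s\in\R$, $\sup_\vf\|\cT(\vf)^{\pm1}\|_{\cL(H^s)}<\infty$. For every $f\in H^\infty$, the map $\vf\mapsto\cT(\vf)f$ belongs to $C^\infty(\T^2;H^\infty)$.
\item[(iii)] $H_\infty$ has an orthonormal basis of eigenvectors in $H^\infty$. For every $s\in\R$, the norms $\|H_\infty^sf\|$ and $\|(1+H_*)^sf\|$ are equivalent.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:main}
Let $\omega\in\Omega_\infty$ and $s\in\R$. There is $C=C(s,\omega,V)$ such that every solution of \eqref{eq:main} with $u(0)\in H^s$ satisfies
\[
C^{-1}\|u(0)\|_{H^s}\le\|u(t)\|_{H^s}\le C\|u(0)\|_{H^s}\qquad\forall\,t\in\R,
\]
and is almost periodic in $H^s$. The Floquet operator $-\im\omega\cdot\partial_\vf+H_*+V$ on $L^2(\T^2\times M)$ has an orthonormal basis of smooth eigenfunctions.
\end{cor}

Indeed, the bounds follow at once from (i)--(iii). If $(f_\alpha)$ is the basis in (iii), the finite combinations of the $\cT(0)f_\alpha$ are dense in $H^s$ and generate quasi-periodic solutions. The Floquet eigenfunctions are $e^{\im\ell\cdot\vf}\cT(\vf)f_\alpha$, $\ell\in\Z^2$.

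The geometry of $M$ serves only to make the driving smoothing. If it is smoothing from the start, no condition on the spectral gaps is needed.

\begin{thm}\label{thm:abstract}
Let $H_0\ge1$ be self-adjoint on a separable Hilbert space, with $\Tr H_0^{-p}<\infty$ for some $p$. Let $V(\vf)$ be self-adjoint, and assume that for every $m$ the map $\vf\mapsto H_0^mV(\vf)H_0^m$ is smooth on $\T^2$ in operator norm. Then Theorem \ref{thm:main} holds with $H_*=H_0$ and with $H^s$ replaced by the scale of spaces defined by the powers of $H_0$.
\end{thm}

\begin{rem}
Some frequencies must be excluded, since resonant drivings can produce unbounded orbits \cite{Bou}. We make no claim that $\cT$ is close to the identity.
\end{rem}

\begin{rem}
Theorem \ref{thm:main} covers $\im u_t=Bu+v(\omega t,x)u$, where $B=\sqrt{-\partial_{xx}+q(x)}$ is the operator of \cite{Fr}. For the second order wave equation the $L^2$ conservation law is lost and Corollary \ref{cor:main} is false. For instance, Mathieu's equation gives exponentially growing solutions of $u_{tt}-u_{xx}+(1+\cos\omega_1t)u=0$ for an open set of $\omega_1$.
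\end{rem}

\begin{rem}
We do not treat three or more frequencies, nor multiplicative potentials on $\T^d$ with $d\ge2$. Two frequencies enter through the fact that the lattice of Fourier modes on a Poincar\'e section is one dimensional.
\end{rem}

\subsection{Scheme of the proof}

\noindent{\bf The regularizing normal form.} In Section \ref{sec:nf} we conjugate \eqref{eq:main} to a constant operator plus a smoothing remainder, by the method of \cite{BGMR,FGN}. The remainder is not small. The evolution over one period of the second angle is a unitary operator $U$ on $\ell^2(\Z;L^2(M))$, where $n\in\Z$ is the Fourier index of the first angle. Reducibility amounts to localization for $U$, as in \cite{JLe}.

There is a real obstruction: a wave may travel along $\Z$ forever. In finite dimension this happens for cocycles of nonzero degree \cite{Fra,Kri}, and it is known in physics as topological frequency conversion \cite{MRH}. We measure the obstruction by a number $\rho\ge0$, the flux, which is the asymptotic trace norm of the mean velocity.
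\\[1mm]
\noindent{\bf Complex frequencies.} In Section \ref{sec:complex} we show that, for almost every $\omega$, no wave is perfectly transmitted from $n=+\infty$ to $n=-\infty$. Giving $\omega_1$ an imaginary part produces absorption on one half of $\Z$ and gain on the other. A perfectly transmitted wave makes a certain Fredholm determinant small on the real axis. This determinant is holomorphic in $\omega_1$, and it is bounded below when $\Ima\omega_1$ is large, that is, when the complex driving is fast. Hence it cannot be small on a real set of positive measure. Complex frequencies in small divisor problems go back to Arnold \cite{Arn}.
\\[1mm]
\noindent{\bf Quantization of the flux.} In infinite dimension the mean ergodic theorem fails in trace norm, because mass can drift to high modes. So positive flux does not by itself give waves with nonzero speed. In Section \ref{sec:flux} we prove instead that the number of open channels is at most $\rho$, while $\rho$ is at most the sum of their transmission amplitudes. All open channels are therefore perfect, and $\rho=0$. This is in the spirit of Kotani theory \cite{KS}. The first inequality comes from Jensen's formula with exponential weights, and its leading term does not depend on the number of modes.
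\\[1mm]
\noindent{\bf Barriers and Melnikov conditions.} When $\rho=0$, the same inequality gives many intervals of $\Z$ on which all generalized eigenfunctions are very small. In Section \ref{sec:loc} we cut along these barriers and eliminate double resonances, following the general strategy of Bourgain and Goldstein \cite{BGo}. Barriers are used in a similar way in \cite{JLi}, and transversality of finite volume eigenvalues is used for a kicked rotor model in \cite{SW}.

\section{Functional settings}\label{sec:fun}

We prove both theorems together. Throughout, $H_0\ge1$ is self-adjoint on $\cH$ and $\Tr H_0^{-p}<\infty$ for an integer $p\ge1$. The space $\cH^s$ has norm $\|H_0^sf\|$, and
\[
\cS:=\bigcap_{s\ge 0}\cL(\cH^{-s},\cH^s),\qquad \Pi_\Lambda:=\one(H_0\le\Lambda),\qquad \rank\Pi_\Lambda\le C\Lambda^p .
\]
Here $\one(\cdot)$ denotes a spectral projection. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms, $\Ima B:=(B-B^*)/2\im$, and $\la n\ra:=1+|n|$. Scalar products are linear in the second entry. Lebesgue measure on $\T$ and on the unit circle $\mathbb S$ is normalized. The symbol $\OL$ denotes a quantity bounded by $C_m\Lambda^{-m}$ for every $m$.

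\subsection{Pseudodifferential calculus}

Let $\Psi^r$ be the Fr\'echet space of scalar pseudodifferential operators on $M$ with symbols in $S^r_{1,0}$. We use the following standard facts; see \cite{BGMR,FGN} and, for exponentials, \cite{Bea}.
\begin{itemize}
\item[(P1)] Products $\Psi^r\times\Psi^{r'}\to\Psi^{r+r'}$ and commutators $\Psi^r\times\Psi^{r'}\to\Psi^{r+r'-1}$ are continuous. The map $X\mapsto e^X$ is holomorphic on $\Psi^0$ and Lipschitz on bounded sets.
\item[(P2)] (\cite{Wei,CdV}) There is a self-adjoint $K\ge1$ with $K-\sqrt{-\Delta}\in\Psi^{-1}$ and $\spec K\subset\N+c$ for some $c\in\R$.
\item[(P3)] (Egorov) The map $P\mapsto(e^{\im\sigma K}Pe^{-\im\sigma K})_{\sigma\in\T}$ is continuous from $\Psi^r$ to $C^\infty(\T;\Psi^r)$.
\end{itemize}
For Theorem \ref{thm:main} we take $\cH=L^2(M)$ and $H_0=K^\mu$, where $\mu\in\{1,2\}$ is the order of $H_*$. We absorb $H_*-H_0\in\Psi^0$ into $V$.

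\subsection{Real and complex parameters}

After reflecting $\vf_2$ if necessary, we may assume $\omega_2>0$ and write $\omega=\lambda^{-1}(\xi,2\pi)$. Rescaling time by $\lambda$, and allowing a complex value $\zeta$ in place of $\xi$, the Floquet operator on $L^2(\T^2;\cH)$ becomes
\[
\cK:=\cD_\zeta+\lambda(H_0+V(\vf)),\qquad \cD_\zeta:=-\im\zeta\partial_{\vf_1}-2\pi\im\,\partial_{\vf_2}.
\]
Fix $\gamma\in(0,1)$ and put $Y:=2\gamma^{-1}(1+\sup_\vf\|V(\vf)\|)$. For $\ell\in\Z^3$ let $d_\ell(\zeta,\lambda):=\zeta\ell_1+2\pi\ell_2+\lambda\ell_3$. We define the compact sets
\begin{align*}
\cO&:=\{(\xi,\lambda)\in\R\times[\gamma,\gamma^{-1}]:\ |\xi|\le\gamma^{-1},\ |d_\ell|\ge\gamma|\ell|^{-3}\ \ \forall\ell\ne0\},\\
\cO^\C&:=\{(\zeta,\lambda)\in\C\times[\gamma,\gamma^{-1}]:\ |\zeta|\le3Y,\ |d_\ell|\ge\tfrac\gamma2|\ell|^{-3}\ \ \forall\ell\ne0\}.
\end{align*}
As $\gamma\to0$, the sets $\cO$ exhaust almost all of $\R\times(0,\infty)$. It therefore suffices to prove the theorems for almost every point of $\cO$, with $\gamma$ fixed.

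A map from $\cO^\C$ to a Fr\'echet space is called \emph{admissible} if it is Lipschitz in every seminorm and, for each $\lambda$, holomorphic in $\zeta$ in the interior of the corresponding slice.

\section{The regularizing normal form}\label{sec:nf}

\begin{prop}{\bf (Normal form).}\label{prop:nf}
For $(\zeta,\lambda)\in\cO^\C$ there is an operator $\Phi(\vf)$, with $\Phi^{\pm1}\in C^\infty(\T^2;\cL(\cH^s))$ for all $s$, such that
\begin{equation}\label{eq:nf}
\Phi^{-1}\cK\Phi=\widetilde\cK:=\cD_\zeta+\lambda H_0+Z+R(\vf).
\end{equation}
Here $Z\in\cL(\cH)$ and $R\in C^\infty(\T^2;\cS)$ are admissible. The operator $Z$ commutes with $H_0$, and its Lipschitz constant in $\zeta$ is at most $1/8$. For real $\zeta$, $\Phi$ is unitary and $Z,R$ are self-adjoint.
\end{prop}

\begin{proof}
For Theorem \ref{thm:abstract} take $\Phi={\rm Id}$, $Z=0$, $R=\lambda V$. We turn to Zoll manifolds. All families below are admissible.

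\noindent{\bf Step I).} Suppose that $\cK$ has been conjugated to $\cK_j=\cD_\zeta+\lambda K^\mu+Z_j+P$, where $Z_j\in\Psi^0$ is independent of $\vf$ and commutes with $K$, and $P\in C^\infty(\T^2;\Psi^{-j})$. We start from $Z_0=0$, $P=\lambda V$. By (P3),
\[
P=\sum_{\ell\in\Z^3}P_\ell\,e^{\im(\ell_1\vf_1+\ell_2\vf_2)},\qquad [K,P_\ell]=\ell_3P_\ell,
\]
with $P_\ell$ rapidly decreasing in $\Psi^{-j}$. Define $X_j=\sum_{\ell\ne0}X_{j,\ell}\,e^{\im(\ell_1\vf_1+\ell_2\vf_2)}$ by
\[
X_{j,\ell}:=-\frac{P_\ell}{d_\ell}\quad\text{if $\mu=1$ or $\ell_3=0$},\qquad
X_{j,\ell}:=-\frac{K^{-1}P_\ell+P_\ell K^{-1}}{4\lambda\ell_3}\quad\text{otherwise}.
\]
Then $X_j$ has order $-j$, and it is skew-adjoint for real $\zeta$ because $P_\ell^*=P_{-\ell}$. Using $[K^2,X_{j,\ell}]=\ell_3(KX_{j,\ell}+X_{j,\ell}K)$ and (P1), we find $[\cK_j,X_j]=P_0-P$ modulo order $-j-1$. Hence
\[
\cK_{j+1}:=e^{-X_j}\cK_je^{X_j}=\cK_j+\int_0^1e^{-\sigma X_j}[\cK_j,X_j]e^{\sigma X_j}\,d\sigma
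\]
has the required form, with $Z_{j+1}=Z_j+P_0$. Note that $Z_1$ does not depend on $\zeta$.

\noindent{\bf Step II).} The previous step remains valid if $X_j$ is replaced by $(1-\Pi_{\Lambda_j})X_j(1-\Pi_{\Lambda_j})$, since the difference is smoothing. We do this for $j\ge1$, choosing $\Lambda_j$ so large that the new $X_j$ has norm at most $2^{-j}$ in
\[
{\rm Lip}\big(\cO^\C;C^j(\T^2;\cL(H^{-j/4},H^{j/4}))\big).
\]
Then $\Phi:=e^{X_0}e^{X_1}\cdots$ converges. The tail $e^{X_j}e^{X_{j+1}}\cdots$ and its inverse belong to ${\rm Id}+C^\infty(\T^2;\cL(H^{-j/4},H^{j/4}))$. Consequently $\Phi^{-1}\cK\Phi=\cD_\zeta+\lambda H_0+W$, where
\[
W-Z_j\in C^\infty\big(\T^2;\cL(H^{2-j/4},H^{j/4-2})\big)\qquad\forall\,j\ge8 .
\]
Let $Z$ be the average of $e^{\im\sigma K}W(\vf)e^{-\im\sigma K}$ over $(\vf,\sigma)\in\T^3$. Then $Z$ commutes with $K$ and $R:=W-Z\in C^\infty(\T^2;\cS)$. Moreover $Z-Z_1$ is admissible in $\cL(L^2,H^1)$. So for large $\Lambda$ the Lipschitz constant of $(1-\Pi_\Lambda)Z$ in $\zeta$ is at most $1/8$. We move $\Pi_\Lambda Z$ into $R$.
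\end{proof}

\noindent{\bf The monodromy operator.} Let $(\xi,\lambda)\in\cO$ and $N:=\lambda H_0+Z$. For $\theta\in\T$ let $A_t(\theta)$ be the unitary solution of
\[
\im\partial_tA_t=\big(N+R(\theta+\xi t,2\pi t)\big)A_t,\qquad A_0={\rm Id}.
\]
The group $e^{-\im tN}$ is unitary on every $\cH^s$. By Duhamel's formula,
\begin{equation}\label{eq:smoothing}
A_t-e^{-\im tN}\ \text{ is bounded in }C^\infty(\T;\cS)\text{ for bounded }t.
\end{equation}
On $\bH:=L^2(\T;\cH)=\ell^2(\Z;\cH)$ we set
\[
\sn:=-\im\partial_\theta,\qquad U(t):=e^{-\im t\xi\sn}A_t,\qquad U:=U(1),\qquad A:=A_1 .
\]
Thus $U(t)$ is the propagator of the $1$-periodic equation
\begin{equation}\label{eq:periodic}
\im\dot w=\big(\xi\sn+N+R(\cdot,2\pi t)\big)w .
\end{equation}
A multiplication operator $F\in C^\infty(\T;\cS)$ has matrix blocks $\widehat F(n-n')$, and
\begin{equation}\label{eq:decay}
\|H_0^m\widehat F(k)H_0^m\|_1\le C_m\la k\ra^{-m}\qquad\forall\,m .
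\end{equation}
In particular, uniformly over all intervals $I\subset\Z$,
\begin{equation}\label{eq:comm}
\|[F,\one(\sn\in I)]\|_1\le C,\qquad \|[F,\Pi_\Lambda]\|=\OL .
\end{equation}
By \eqref{eq:smoothing}, the bounds \eqref{e:dummy} \eqref{eq:comm} hold for $U(t)$ as well, for bounded $t$.

Put $\chi:=\one(\sn\ge1)$ and $G:=\la\sn\ra^{-1}H_0^{-p}$. The operator $G$ is Hilbert--Schmidt on $\bH$, and $U(t)$ acts boundedly on $G^{-1}\bH$. For $z\in\mathbb S$ let
\[
\cE_z:=\{\psi\in G^{-1}\bH:\ U\psi=z\psi\}.
\]
For $q\in\Z$,
\begin{equation}\label{eq:shift}
\psi\in\cE_z\ \Longrightarrow\ e^{-\im q\theta}\psi\in\cE_{ze^{\im q\xi}},\qquad \|Ge^{-\im q\theta}\psi\|\le\la q\ra\|G\psi\|.
\end{equation}

We recall the generalized eigenfunction expansion \cite{Ber}. Suppose that $w\mapsto\hat w$ represents $U$, on a reducing subspace, as multiplication by $z$ on $\int^\oplus\mathfrak h_z\,d\nu(z)$. Then for $\nu$-almost every $z$ there is an injective linear map $\Psi_z:\mathfrak h_z\to\cE_z$, and
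\begin{equation}\label{eq:expansion}
\int\|G\Psi_z\|_2^2\,d\nu\le\|G\|_2^2,\qquad Gw=\int G\Psi_z\hat w(z)\,d\nu .
\end{equation}

\section{Complex frequencies}\label{sec:complex}

We use the regularized determinant $\det_2$. For a Hilbert--Schmidt operator $T$ it satisfies \cite[XI.6]{DS}
\begin{equation}\label{eq:carleman}
|{\det}_2(1+T)|\le e^{\|T\|_2^2/2},\qquad |{\det}_2(1+T)|\,\|(1+T)^{-1}\|\le e^{(1+\|T\|_2^2)/2}.
\end{equation}
It vanishes exactly when $1+T$ is not invertible. If $(1+T)^{-1}=1+T'$, then
\begin{equation}\label{eq:detinv}
{\det}_2(1+T)\,{\det}_2(1+T')=e^{\Tr TT'} .
\end{equation}

\begin{thm}{\bf (No perfect transmission).}\label{thm:transm}
For every $\lambda$ and almost every $\xi$ with $(\xi,\lambda)\in\cO$, the only $w\in\bH$ satisfying
\begin{equation}\label{eq:through}
\sum_{k\in\Z}\|GU^kw\|^2<\infty,\qquad \lim_{k\to+\infty}\|\chi U^kw\|=0,\qquad \lim_{k\to-\infty}\|(1-\chi)U^kw\|=0
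\end{equation}
is $w=0$.
\end{thm}

\begin{proof}
Fix $\lambda$ such that $\cC:=\{\xi:(\xi,\lambda)\in\cO\}$ is not empty. We work in $L^2(\T^2;\cH)$, where $\sn,\chi,G$ act through the variable $\theta=\vf_1$. Let $E\in[0,2\pi]$ and let $\eta>0$ be small. Constants do not depend on $E$ or $\eta$, unless indicated.

\noindent{\bf Step I). The complex domain.} Let
\[
\Omega:=\{\zeta=x+\im y:\ |x|<Y,\ \dist(x,\cC)<y<2Y\},\qquad \zeta_0:=\im Y\in\Omega .
\]
Its boundary is a rectifiable Jordan curve containing $\cC$. On $\overline\Omega$ we have both $|d_\ell|\ge y|\ell_1|$ and $|d_\ell|\ge\gamma|\ell|^{-3}-y|\ell_1|$. Hence $\overline\Omega\times\{\lambda\}\subset\cO^\C$. Every $\zeta\in\overline\Omega$ lies within $\sqrt2\,y$ of $\cC$, where $Z$ and $R$ are self-adjoint. Therefore
\begin{equation}\label{eq:imag}
\|\Ima Z\|\le y/4,\qquad \|\Ima R\|\le C_0y .
\end{equation}

\noindent{\bf Step II). A dissipative reference operator.} Put $\sg:=2\chi-1=\sgn(\sn-\frac12)$ and
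\[
\chi_\pm:=\one\big(\pm(\sn-\tfrac12)>4C_0\big),\qquad R^\sharp:=\chi_+R\chi_++\chi_-R\chi_- .
\]
For $\zeta\in\overline\Omega$ define
\begin{align*}
\cM&:=\sg\,(\widetilde\cK-\zeta/2-E)+\im\eta,\\
\cA_0&:=\sg\,(\cD_\zeta+\lambda H_0-\zeta/2-E)+\im\eta,\\
\cA&:=\cA_0+\sg\,(Z+R^\sharp)+\im G^2 .
\end{align*}
The block $(n,n')$ of $R-R^\sharp$ vanishes unless $|n|+|n'|\le|n-n'|+8C_0+1$. By \eqref{eq:decay},
\begin{equation}\label{eq:MA}
\cM=\cA+GBG,
\end{equation}
where the bounded operator $B=B(\zeta)$ is norm continuous on $\overline\Omega$ and holomorphic in $\Omega$. Let $\beta:=\sup\|B\|$.

The operator $\cA_0$ is diagonal, with imaginary part $y|\sn-\frac12|+\eta$. Since $\sg$ commutes with $Z$ and $R^\sharp$, \eqref{eq:imag} gives
\begin{equation}\label{eq:diss}
\Ima\cA\ge\tfrac y4|\sn-\tfrac12|+\eta+G^2 .
\end{equation}
The operators $\cA$ and $\cA^*$ have the same domain, and by \eqref{eq:diss} both are bounded below. So $\cA$ is invertible. Testing \eqref{eq:diss} on $\cA^{-1}f$ gives
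\begin{equation}\label{eq:ward}
\|\cA^{-1}\|\le\eta^{-1},\qquad \|G\cA^{-1}\|\le\eta^{-1/2}.
\end{equation}

Let $\cX:=G\cA^{-1}G$. Since $\sn G$ and $[\sn,\cA]$ are bounded, $\|\sn\cA^{-1}G\|\le C_\eta$. The resolvent identity then shows that $\cX$ is norm continuous in $(\zeta,E)\in\overline\Omega\times[0,2\pi]$ and holomorphic in $\zeta\in\Omega$. By \eqref{eq:diss},
\[
-\Ima\cX=G(\cA^{-1})^*(\Ima\cA)\cA^{-1}G\ge\cX^*\cX .
\]
Therefore
\begin{equation}\label{eq:majorant}
\|\cX\|_2^2\le h(\zeta):=\Tr(-\Ima\cX).
\end{equation}
The function $h$ is a sum of nonnegative harmonic functions. By Harnack's theorem it is harmonic in $\Omega$ as soon as it is finite at one point.

\noindent{\bf Step III). Estimates at $\zeta_0$.} At $\zeta_0$, \eqref{eq:diss} gives $\|\la\sn\ra^{1/2}\cA^{-1}\|\le C$, and we also have $\Ima\cA\le C\la\sn\ra$. Writing $\cA^{-1}=\cA_0^{-1}-\cA^{-1}(\cA-\cA_0)\cA_0^{-1}$, we obtain
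\begin{align*}
h(\zeta_0)&\le C\|\la\sn\ra^{1/2}\cA_0^{-1}G\|_2^2\\
&\le C\,\Tr H_0^{-2p}\sum_{n\in\Z}\la n\ra^{-2}\sup_{c\in\R}\sum_{n_2\in\Z}\frac{\la n\ra}{(2\pi n_2+c)^2+\la n\ra^2}\le C .
\end{align*}

The diagonal operator $\cD_{\zeta_0}+\lambda H_0-\zeta_0/2-E$ has entries of modulus at least $Y/2\ge1+\lambda\sup\|V\|$. Hence $\cK-\zeta_0/2-E$ has an inverse of norm at most $1$. By \eqref{eq:nf}, $\|\cM^{-1}\|\le C$ at $\zeta_0$ for small $\eta$.

By \eqref{eq:MA}, $(1+\cX B)^{-1}=1-G\cM^{-1}GB$. So at $\zeta_0$ both $T=\cX B$ and $T'=-(1+T)^{-1}T$ have bounded Hilbert--Schmidt norm. Now \eqref{eq:carleman} and \eqref{eq:detinv} give
\[
|{\det}_2(1+\cX B)(\zeta_0)|\ge C^{-1}.
\]

\noindent{\bf Step IV). Estimates on the real axis.} By \eqref{eq:majorant}, $\cX B$ is locally bounded, hence holomorphic, in Hilbert--Schmidt norm. Thus
\[
g:=\tfrac12+\tfrac12\beta^2h-\log|{\det}_2(1+\cX B)|
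\]
is superharmonic in $\Omega$, and $g(\zeta_0)\le C$. By \eqref{eq:carleman},
\[
g\ge f_\eta(\cdot,E):=\log^+\|(1+\cX B)^{-1}\|\qquad\text{in }\Omega .
\]
The function $f_\eta$ is continuous from $\overline\Omega\times[0,2\pi]$ to $[0,\infty]$. Let $\mathfrak m$ be the harmonic measure of $\Omega$ at $\zeta_0$. By the minimum principle, $g$ dominates the harmonic function with boundary values $\min(f_\eta,t)$, for every $t$. Hence $\int_{\partial\Omega}f_\eta(\cdot,E)\,d\mathfrak m\le C$.

By the theorem of F.\ and M.\ Riesz \cite[Chapter VI]{GM}, $\mathfrak m$ and arc length on $\partial\Omega$ have the same null sets. Integrate in $E$ and apply Fatou's lemma along $\eta=1/j$. We find that, for almost every $\xi\in\cC$, there is a sequence $\eta_j\to0$ with
\begin{equation}\label{eq:tight}
\sup_j\int_0^{2\pi}f_{\eta_j}(\xi,E)\,dE<\infty .
\end{equation}

\noindent{\bf Step V). Conclusion.} Fix such a $\xi$, let $w$ satisfy \eqref{eq:through}, and set $w(t):=U(t)w$. The operators $GU(t)G^{-1}$ and $[\chi,U(t)]G^{-1}$ are bounded for $t\in[0,1]$. Therefore $\int_\R\|Gw(t)\|^2dt<\infty$, and
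\[
r(t):=(1+\sg\sgn t)\,w(t)\to0\qquad\text{as }|t|\to\infty .
\]
For $F\in L^2(\R;\bH)$ define, with $\vf_2=2\pi t$,
\[
(\mathcal P_EF)(\cdot,\vf_2):=\sum_{k\in\Z}e^{\im(E+\xi/2)(t+k)}F(t+k).
\]
By Parseval's identity, $\int_0^{2\pi}\|\mathcal P_EF\|^2\frac{dE}{2\pi}=\int_\R\|F\|^2dt$. Let $\phi_\eta:=\mathcal P_E(e^{-\eta|t|}w(t))$. Since $w(t)$ solves \eqref{eq:periodic},
\[
\cM\phi_\eta=\im\eta\,\mathcal P_E(e^{-\eta|t|}r(t)),\qquad\text{so that}\qquad \int_0^{2\pi}\|\cM\phi_\eta\|^2dE=o(\eta).
\]
By \eqref{eq:MA}, $(1+\cX B)G\phi_\eta=G\cA^{-1}\cM\phi_\eta$. With \eqref{eq:ward} this gives
\[
\|G\phi_\eta\|\le e^{f_\eta(\xi,E)}\,\eta^{-1/2}\|\cM\phi_\eta\|
\]
wherever $f_\eta$ is finite. By \eqref{eq:tight} and Markov's inequality, $G\phi_{\eta_j}\to0$ in measure with respect to $E$. On the other hand, $G\phi_\eta\to\mathcal P_E(Gw(t))$ in $L^2(dE)$. Hence $Gw(t)\equiv0$, and $w=0$.
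\end{proof}

\section{Quantization of the flux}\label{sec:flux}

For a multiplication operator $F(\theta)$ let $\tau(F):=\int_\T\Tr F(\theta)\,d\theta$. Conjugation by $U$ preserves the multiplication operators and $\tau$. For $T\in\N$ the mean velocity is
\begin{equation}\label{eq:velocity}
v_T:=\frac1T\big(U^{-T}\sn U^T-\sn\big)=-\frac1T\int_0^TA_t^*\,(\partial_{\vf_1}R)(\theta+\xi t,2\pi t)\,A_t\,dt .
\end{equation}
It is a self-adjoint element of $C^\infty(\T;\cS)$, and
\[
v_T=\frac1T\sum_{k=0}^{T-1}U^{-k}v_1U^k,\qquad v_1=-\im A^*\partial_\theta A,\qquad \tau(v_1)=0 .
\]
The last identity holds because $\Tr v_1$ is a $\theta$-derivative. We define the \emph{flux}
\[
\rho=\rho(\xi,\lambda):=\inf_{T\in\N}\tau(|v_T|)<\infty .
\]
By \eqref{eq:velocity} it is an infimum of continuous functions on $\cO$, hence measurable.

\subsection{Counting the open channels}

For $\Lambda\in\N$ let $P_\Lambda:=\one(|\sn|\le\Lambda)\,\Pi_\Lambda$.

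\begin{prop}\label{prop:count}
Let $(\xi,\lambda)\in\cO$. For large $\Lambda$ there are an open set $\cZ_\Lambda\subset\mathbb S$ and a measurable function $\kappa_\Lambda:\cZ_\Lambda\to\N\cup\{0\}$ with the following properties.
\begin{itemize}
\item[(i)] As $\Lambda\to\infty$, $|\cZ_\Lambda|\to1$ and $\limsup\int_{\cZ_\Lambda}\kappa_\Lambda\,dz\le\rho$.
\item[(ii)] For each $z\in\cZ_\Lambda$ there is a subspace $\mathcal V\subset\bH$ of dimension at most $\kappa_\Lambda(z)$ such that
\[
\dist(P_\Lambda\psi,\mathcal V)\le\OL\|G\psi\|\qquad\forall\,\psi\in\cE_z ,
\]
uniformly in $z$.
\item[(iii)] The set $\{z\in\cZ_\Lambda:\kappa_\Lambda(z)=0\}$ is a union of at most $C\Lambda^{2p+3}$ arcs.
\end{itemize}
\end{prop}

\begin{proof}
Set
\[
L:=\Lambda^{p+3},\qquad b:=\Lambda^{-p-1},\qquad P:=\one(|\sn|\le L)\Pi_\Lambda,\qquad D:=\rank P\le C\Lambda^{2p+3}.
\]
Thus $b\Lambda\le1$, $bL=\Lambda^2$ and $b^2D\le C\Lambda$. Let $U^\Lambda$ be obtained from $U$ by deleting the blocks with $|n-n'|>\Lambda$. On the range of $P$ define
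\[
W:=PU^\Lambda P,\qquad W_b:=e^{-b|\sn|}We^{b|\sn|}.
\]
Let $\cZ_\Lambda:=\{z:\|(z-W)^{-1}\|<D^3\}$. Let $\kappa_\Lambda(z)$ be the number of singular values of $(z-W_b)^{-1}$ that are at least $e^{\Lambda^2-\Lambda}$.

\noindent{\bf Proof of (i).} The matrix $W$ is within $\OL$ of the contraction $PUP$ in trace norm. By Lemma \ref{lem:jensen}, $|\mathbb S\setminus\cZ_\Lambda|\le2/\log(D/3)\to0$.

Now fix $T$; constants may depend on it. The multiplication operator
\[
S:=\frac1T\sum_{k=0}^{T-1}(U^{-k}\sn U^k-\sn)\in C^\infty(\T;\cS)
\]
satisfies $[\sn+S,U]=Uv_T$. Put
\[
\pi_\pm:=\one(1\le\pm\sn\le L),\qquad \sigma:=\pi_+-\pi_-,\qquad S':=P\sigma SP,\qquad \widetilde W:=e^{-bS'}W_be^{bS'} .
\]
We expand the weights in the blocks of $W_b$, using $b|n-n'|\le1$ and \eqref{eq:decay}. This gives
\begin{equation}\label{eq:taylor}
\widetilde W=PUP-b\,[\,|\sn|+S',PUP\,]+O(b^2)
\end{equation}
in operator norm. The trace norm of the error is $O(b^2D)=O(\Lambda)$.

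Write $\equiv$ for equality up to a term of trace norm $O(1)$. The number $|n|-|n'|-(n-n')\sgn n$ vanishes if $nn'>0$, and its modulus is at most $2|n-n'|$. So \eqref{eq:decay} gives $[|\sn|,PUP]\equiv P\sigma[\sn,U]P$. By \eqref{eq:comm}, $[S',PUP]\equiv P\sigma[S,U]P$. Using \eqref{eq:comm} once more,
\[
[\,|\sn|+S',PUP\,]\equiv P\sigma Uv_TP\equiv PU(\pi_+v_T\pi_+-\pi_-v_T\pi_-)P .
\]

Split $v_T=v^+-v^-$ into its positive and negative parts. For large $\Lambda$ the operator
\[
\mathsf C:=PU\big(1-b\,\pi_+v^+\pi_+-b\,\pi_-v^-\pi_-\big)P
\]
is a contraction. The positive operator $b(\pi_+v^-\pi_++\pi_-v^+\pi_-)$ has trace $bL\,\tau(|v_T|)$. Hence, by \eqref{eq:taylor},
\[
\|\widetilde W-\mathsf C\|_1\le\Lambda^2\tau(|v_T|)+O(\Lambda).
\]
The singular values of $(z-\widetilde W)^{-1}$ and $(z-W_b)^{-1}$ differ by a factor at most $2$ for large $\Lambda$. Lemma \ref{lem:jensen} therefore yields
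\[
\big(\Lambda^2-\Lambda-\log(6D^2)\big)\int_{\cZ_\Lambda}\kappa_\Lambda\,dz\le\Lambda^2\tau(|v_T|)+O(\Lambda).
\]
Let $\Lambda\to\infty$ and then take the infimum over $T$.

\noindent{\bf Proof of (ii).} For $\psi\in\cE_z$ we have $(z-W)P\psi=f_1+f_2$, where
\[
f_1:=PU^\Lambda\one(|\sn|>L)\Pi_\Lambda\psi,\qquad f_2:=P(U-U^\Lambda)\psi+PU^\Lambda(1-\Pi_\Lambda)\psi .
\]
By \eqref{eq:smoothing} and \eqref{eq:decay}, $\|f_2\|\le\OL\|G\psi\|$. For $z\in\cZ_\Lambda$ the same bound holds for $(z-W)^{-1}f_2$.

The vector $f_1$ is supported in $|n|\ge L-\Lambda$, and $\|f_1\|\le\Lambda^C\|G\psi\|$. Write
\[
P_\Lambda(z-W)^{-1}f_1=P_\Lambda e^{b|\sn|}\,(z-W_b)^{-1}\,e^{-b|\sn|}f_1 .
\]
Here $\|P_\Lambda e^{b|\sn|}\|\le e$ and $\|e^{-b|\sn|}f_1\|\le e^{1-\Lambda^2}\|f_1\|$. The middle factor is the sum of a matrix of rank $\kappa_\Lambda(z)$ and a matrix of norm at most $e^{\Lambda^2-\Lambda}$. This proves (ii).

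\noindent{\bf Proof of (iii).} The set is defined by two strict inequalities of the form $(z-W')^*(z-W')-c>0$, with $W'=W$ and $W'=W_b$. The determinant of each left-hand side is a trigonometric polynomial of degree at most $D$. Neither is identically zero if the set is not empty. So the set has at most $4D$ boundary points.
\end{proof}

\subsection{Vanishing of the flux}

\begin{thm}\label{thm:flux}
For almost every $(\xi,\lambda)\in\cO$ we have $\rho(\xi,\lambda)=0$.
\end{thm}

\begin{proof}
Since $\rho$ is measurable, it suffices by Fubini's theorem to consider parameters for which the conclusion of Theorem \ref{thm:transm} holds.

\noindent{\bf Step I). The flux matrix.} The current through the origin is
\[
J:=U^*\chi U-\chi=A^*[\chi,A].
\]
By \eqref{eq:smoothing} and \eqref{eq:decay}, $G^{-m}JG^{-m}$ is bounded for every $m$. In particular $J$ is of trace class. Let $J_0:=G^{-1}JG^{-1}$.

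Apply \eqref{eq:expansion} to the absolutely continuous subspace of $U$, with $d\nu=dz$; some fibers may be $\{0\}$. Define the self-adjoint trace class operators
\[
F_z:=(G\Psi_z)^*J_0\,(G\Psi_z)\quad\text{on }\mathfrak h_z .
\]
If $\hat w$ is bounded, the vectors $GU^kw$ are the Fourier coefficients of the square integrable function $G\Psi_z\hat w(z)$. Parseval's identity gives $\sum_k\|GU^kw\|^2<\infty$ and
\begin{equation}\label{eq:telescope}
\int\la\hat w,F_z\hat w\ra\,dz=\sum_{k\in\Z}\la U^kw,JU^kw\ra=\lim_{k\to+\infty}\|\chi U^kw\|^2-\lim_{k\to-\infty}\|\chi U^kw\|^2 .
\end{equation}
Hence $\|F_z\|\le1$ almost everywhere.

Moreover, $-1$ is not an eigenvalue of $F_z$ for almost every $z$. Otherwise we could choose a bounded nonzero section $\hat w(z)\in\ker(1+F_z)$, and \eqref{eq:telescope} would force \eqref{eq:through}.

\noindent{\bf Step II). The number of channels is at most $\rho$.} For almost every $z$, the operator $F_z$ is the norm limit of $(P_\Lambda\Psi_z)^*J(P_\Lambda\Psi_z)$. If $z\in\cZ_\Lambda$, Proposition \ref{prop:count}(ii) shows that the latter is within $\OL\|G\Psi_z\|^2$ of an operator of rank at most $\kappa_\Lambda(z)$.

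Take a sequence of values of $\Lambda$ with $\sum|\mathbb S\setminus\cZ_\Lambda|<\infty$. Since rank is lower semicontinuous, $\rank F_z\le\liminf\kappa_\Lambda(z)$ almost everywhere along this sequence. By Fatou's lemma,
\begin{equation}\label{eq:rank}
\int\rank F_z\,dz\le\rho .
\end{equation}

\noindent{\bf Step III). The reverse inequality.} For each $k$, the sum of $\chi(n)-\chi(n')$ over the pairs with $n-n'=k$ equals $k$. So for every bounded multiplication operator $Q$,
\begin{equation}\label{eq:transport}
\Tr(QJ)=\sum_{k\in\Z}k\,\Tr\big(\widehat{QA^*}(-k)\widehat A(k)\big)=\tau(Qv_1).
\end{equation}
Let $Q_T:=\frac1T\sum_{k=0}^{T-1}U^k\sgn(v_T)U^{-k}$. Then
\[
\|Q_T\|\le1,\qquad\|[U,Q_T]\|\le2/T,\qquad \Tr(Q_TJ)=\tau(|v_T|)\ge\rho .
\]
A weak limit point $Q$ of $(Q_T)$ is a contraction that commutes with $U$, and $\Tr(QJ)\ge\rho$.

Any bounded $Q$ commuting with $U$ preserves the singular and absolutely continuous subspaces, and it acts on the latter by fibers $Q_z$. Since $QJ=U^*(Q\chi)U-Q\chi$, the singular subspace contributes nothing to $\Tr(QJ)$, by Lemma \ref{lem:singular}. By \eqref{eq:expansion},
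\begin{equation}\label{eq:fibre}
\Tr(QJ)=\int\Tr\big(J_0\,G\Psi_zQ_z(G\Psi_z)^*\big)\,dz=\int\Tr(Q_zF_z)\,dz .
\end{equation}
For the limit point $Q$ this gives $\rho\le\int\|F_z\|_1\,dz$.

\noindent{\bf Step IV).} Together with \eqref{eq:rank} and $\|F_z\|\le1$, we have
\[
\int\rank F_z\,dz\le\rho\le\int\|F_z\|_1\,dz\le\int\rank F_z\,dz .
\]
So almost everywhere all nonzero eigenvalues of $F_z$ have modulus one. By Step I they equal $+1$, and $F_z\ge0$. Taking $Q={\rm Id}$ in \eqref{eq:transport} and \eqref{eq:fibre}, we conclude that $\rho=\int\Tr F_z\,dz=\tau(v_1)=0$.
\end{proof}

\section{The reducibility transformation}\label{sec:loc}

From now on $a:=6p+11$.

\subsection{Barriers}

\begin{lem}\label{lem:barrier}
Assume $\rho=0$. For large $\Lambda$ and every $z\in\mathbb S$, every interval of $\Lambda^{a-1}$ integers contains a point $q$ such that
\[
\|\one(|\sn-q|\le\Lambda)\Pi_\Lambda\psi\|\le\OL\la q\ra\|G\psi\|\qquad\forall\,\psi\in\cE_z .
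\]
\end{lem}

\begin{proof}
By Proposition \ref{prop:count}(i) and (iii), the set $\{\kappa_\Lambda=0\}$ contains an arc of length $\delta\ge c\Lambda^{-2p-3}$. By the definition of $\cO$, the continued fraction denominators of $\xi/2\pi$ satisfy $q_{j+1}\le Cq_j^3$. Any $q_j$ consecutive points of an orbit of the rotation by $\xi$ are $C/q_j$-dense. Hence among any $C\delta^{-3}\le\Lambda^{a-1}$ consecutive integers there is a $q$ such that $ze^{\im q\xi}$ lies in the arc. Apply Proposition \ref{prop:count}(ii) to $e^{-\im q\theta}\psi$, using \eqref{eq:shift}.
\end{proof}

Let $\Lambda=2^k$. We introduce four boxes $\cB_i=\one(\sn\in I_i)\,\one(H_0\in\mathcal J_i)$, given by
\begin{align*}
I_0&=[-\Lambda^a,\Lambda^a], & \mathcal J_0&=(0,\Lambda],\\
I_1&=[-(4\Lambda)^a,(4\Lambda)^a], & \mathcal J_1&=(2\Lambda,4\Lambda],\\
I_2&=-I_3=[(2\Lambda)^a,(4\Lambda)^a], & \mathcal J_2&=\mathcal J_3=(0,2\Lambda].
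\end{align*}
In terms of the weight $\sw:=\max\{|\sn|^{1/a},H_0\}$,
\begin{equation}\label{eq:cover}
\one(\sw\le\Lambda)=\cB_0,\qquad \one(2\Lambda<\sw\le4\Lambda)\le\cB_1+\cB_2+\cB_3 .
\end{equation}
Let $\widehat\cB_i$ be the box obtained by extending $I_i$ by $\Lambda^a$ on each side. Let $U_i(t)$ be the propagator of the compression of \eqref{eq:periodic} to the range of $\widehat\cB_i$. Then $U_i:=U_i(1)$ is a unitary matrix of size at most $C\Lambda^{a+p}$. Empty boxes are ignored.

\begin{lem}\label{lem:quasi}
Assume $\rho=0$. For $i=0,1,2,3$, uniformly in $z\in\mathbb S$ and $\psi\in\cE_z$,
\[
\dist(z,\spec U_i)\,\|\cB_i\psi\|\le\OL\|G\psi\| .
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:barrier} with $4\Lambda$ in place of $\Lambda$. For large $\Lambda$ it gives points $q_-$ and $q_+$, one on each side of $I_i$, within distance $\Lambda^a/2$ of $I_i$. Put
\[
\pi:=\one(q_-\le\sn\le q_+),\qquad \Pi:=\one(H_0\in\mathcal J_i),\qquad \psi':=\pi\Pi\psi .
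\]
Then
\[
(U-z)\psi'=[U,\pi]\Pi\psi+\pi[U,\Pi]\psi .
\]
By \eqref{eq:smoothing} and \eqref{eq:decay}, the second term is $\OL\|G\psi\|$. Up to an error of the same size, the first term involves $\Pi\psi$ only within distance $4\Lambda$ of $q_\pm$. There $\Pi\psi$ is $\OL\|G\psi\|$, by the choice of $q_\pm$.

Similarly, $\|(1-\widehat\cB_i)U(t)\pi\Pi\|=\OL$ for $t\in[0,1]$. The function $\widehat\cB_iU(t)\psi'$ solves the compressed equation with forcing term $\widehat\cB_iR(1-\widehat\cB_i)U(t)\psi'$. By Duhamel's formula, $\|(U_i-U)\psi'\|\le\OL\|\psi'\|$. Thus $\|(U_i-z)\psi'\|\le\OL\|G\psi\|$. The claim follows, since $U_i$ is unitary and $\|\cB_i\psi\|\le\|\psi'\|$.
\end{proof}

\subsection{Melnikov conditions and measure estimates}

\begin{lem}\label{lem:meln}
For almost every $(\xi,\lambda)\in\cO$ and all sufficiently large $\Lambda=2^k$,
\begin{equation}\label{eq:meln}
\dist(\spec U_0,\spec U_i)\ge\Lambda^{-3a-2p-1},\qquad i=1,2,3 .
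\end{equation}
\end{lem}

\begin{proof}
For $i=1$ we fix $\xi$ and vary $s=\lambda$. For $i=2,3$ we fix $\lambda$ and vary $s=\xi$. Extend $Z+R$ affinely across the gaps of the corresponding slice of $\cO$. This preserves self-adjointness and the Lipschitz constant.

The matrices $U_j$ are then Lipschitz in $s$ on an interval of bounded length. By Duhamel's formula, for almost every $s$,
\[
\im U_j^*\partial_sU_j=\int_0^1U_j(t)^*\,O\,U_j(t)\,dt+O(1),
\]
where $O=H_0$ if $s=\lambda$ and $O=\sn$ if $s=\xi$. The spectra of $O$ on $\widehat\cB_0$ and on $\widehat\cB_i$ lie in intervals at distance at least $\Lambda$ from each other. Hence, for large $\Lambda$, the unitary matrix $W:=U_i\otimes\overline{U_0}$ satisfies
\[
1\le\pm\im W^*\partial_sW\le C\Lambda^a
\]
with a fixed sign. Its size is at most $C\Lambda^{2a+2p}$, and $\dist(1,\spec W)=\dist(\spec U_0,\spec U_i)$.

By Lemma \ref{lem:monotone} and Fubini's theorem, \eqref{eq:meln} fails on a subset of $\cO$ of measure at most $C\Lambda^{-1}$. The Borel--Cantelli lemma concludes the proof.
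\end{proof}

\begin{thm}{\bf (Localization).}\label{thm:loc}
For almost every $(\xi,\lambda)\in\cO$ there are constants $C_m$ such that, for all integers $k,m\ge0$, all $z\in\mathbb S$ and all $\psi\in\cE_z$,
\begin{equation}\label{eq:loc}
\|\one(\sw\le2^k)\psi\|\;\|\sw^m\one(\sw>2^{k+1})\psi\|\le C_m\|G\psi\|^2 .
\end{equation}
In particular $U$ has pure point spectrum, with eigenfunctions in $C^\infty(\T;\cH^\infty)$.
\end{thm}

\begin{proof}
Take parameters as in Theorem \ref{thm:flux} and Lemma \ref{lem:meln}, and let $\Lambda=2^j$ be large. By \eqref{eq:meln}, $z$ is at distance at least $\frac12\Lambda^{-3a-2p-1}$ either from $\spec U_0$ or from each of the other three spectra. We always have $\|\cB_i\psi\|\le C\Lambda^{a+p}\|G\psi\|$. So Lemma \ref{lem:quasi} and \eqref{eq:cover} give
\[
\|\one(\sw\le\Lambda)\psi\|\,\|\one(2\Lambda<\sw\le4\Lambda)\psi\|\le\OL\|G\psi\|^2 .
\]
This is trivial for the finitely many remaining $j$. Multiplying by $(4\Lambda)^m$ and summing over $j\ge k$ proves \eqref{eq:loc}.

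Thus every element of $\cE_z$ belongs to $C^\infty(\T;\cH^\infty)$. By the expansion \eqref{eq:expansion}, the spectral measure of $U$ is carried by the set of its eigenvalues, which is countable.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:abstract}}

Fix parameters as in Theorem \ref{thm:loc}.

\noindent{\bf Step I). Choice of the eigenfunctions.} By \eqref{eq:shift}, the irrational rotation by $\xi$ acts freely on the eigenvalues of $U$. Choose one eigenvalue in each orbit, and an orthonormal basis in each chosen eigenspace. We obtain a family $(\psi_\alpha)$ such that $(e^{\im q\theta}\psi_\alpha)_{q,\alpha}$ is an orthonormal basis of $\bH$.

For a unit vector $\psi$, let $\Lambda(\psi)$ be the smallest $2^k$, $k\ge0$, with $\|\one(\sw\le2^k)\psi\|^2\ge\frac12$. Replace each $\psi_\alpha$ by a translate $e^{\im q\theta}\psi_\alpha$ for which $\Lambda(\cdot)$ is minimal, and call this minimum $\Lambda_\alpha$. By Bessel's inequality,
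\begin{equation}\label{eq:number}
\#\{\alpha:\Lambda_\alpha\le\Lambda\}\le2\rank\one(\sw\le\Lambda)\le C\Lambda^{a+p}.
\end{equation}

By \eqref{eq:loc}, $\|\sw^m\one(\sw>2\Lambda_\alpha)\psi_\alpha\|\le C_m$ for all $m$. By minimality, every translate $\psi'$ of $\psi_\alpha$ satisfies $\|\one(\sw>\Lambda_\alpha/2)\psi'\|^2\ge\frac12$. So \eqref{eq:loc} also gives $\|\one(\sw\le\Lambda_\alpha/4)\psi'\|=O(\Lambda_\alpha^{-\infty})$. In particular $\Pi_{\Lambda_\alpha/4}\widehat\psi_\alpha(q)=O(\Lambda_\alpha^{-\infty})$, uniformly in $q\in\Z$. Altogether,
\begin{equation}\label{eq:shape}
\psi_\alpha=\one\big(|\sn|\le(2\Lambda_\alpha)^a\big)\,\one\big(\tfrac14\Lambda_\alpha<H_0\le2\Lambda_\alpha\big)\,\psi_\alpha+O(\Lambda_\alpha^{-\infty})
\end{equation}
in every seminorm of $C^\infty(\T;\cH^\infty)$.

\noindent{\bf Step II). The frame on the section.} Orthonormality of the translates means that $\la\psi_\alpha(\theta),\psi_{\alpha'}(\theta)\ra=\delta_{\alpha\alpha'}$ for all $\theta$. Their completeness gives
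\[
\int_\T\sum_\alpha|\la\psi_\alpha(\theta),f\ra|^2d\theta=\|f\|^2\qquad\forall\,f\in\cH .
\]
The integrand is at most $\|f\|^2$. If $f$ is an eigenvector of $H_0$ it is continuous, by \eqref{eq:number} and \eqref{eq:shape}, and hence equal to $\|f\|^2$ everywhere. So $(\psi_\alpha(\theta))_\alpha$ is an orthonormal basis of $\cH$ for every $\theta$.

Consider the unitary map $c\mapsto\sum_\alpha c_\alpha\psi_\alpha(\theta)$. Its block from $\{\Lambda_\alpha=2^k\}$ to $\{2^{k'-1}<H_0\le2^{k'}\}$ has norm at most $1$. If $|k-k'|>2$, this norm is at most $C_m2^{-m\max(k,k')}$ for every $m$, by \eqref{eq:number} and \eqref{eq:shape}. Schur's test, applied to this map and to its adjoint, gives for every $s\in\R$, uniformly in $\theta$,
\begin{equation}\label{eq:equiv}
C_s^{-1}\|f\|_{\cH^s}^2\le\sum_\alpha\Lambda_\alpha^{2s}|\la\psi_\alpha(\theta),f\ra|^2\le C_s\|f\|_{\cH^s}^2 .
\end{equation}

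Define unitary operators $\mathsf E(\theta)$ by $\mathsf E(\theta)\psi_\alpha(0)=\psi_\alpha(\theta)$. By \eqref{eq:equiv}, $\mathsf E(\theta)^{\pm1}$ are uniformly bounded on each $\cH^s$. By \eqref{eq:shape}, each seminorm of $\psi_\alpha$ grows at most polynomially in $\Lambda_\alpha$. With \eqref{eq:number} and \eqref{eq:equiv}, this shows that $\theta\mapsto\mathsf E(\theta)f$ is smooth into $\cH^\infty$ for $f\in\cH^\infty$.

Write the eigenvalue of $\psi_\alpha$ as $e^{-\im\varepsilon_\alpha}$ with $\varepsilon_\alpha\in[\Lambda_\alpha,\Lambda_\alpha+2\pi)$. Define $N_\infty$ by $N_\infty\psi_\alpha(0)=\varepsilon_\alpha\psi_\alpha(0)$. By \eqref{eq:equiv}, $H_\infty:=\lambda^{-1}N_\infty$ satisfies item (iii) of Theorem \ref{thm:main}. The eigenvalue equations for $U$ read
\begin{equation}\label{eq:section}
A(\theta)\mathsf E(\theta)=\mathsf E(\theta+\xi)e^{-\im N_\infty}.
\end{equation}

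\noindent{\bf Step III). Extension to $\T^2$.} For $\vf=(\theta+\xi t,2\pi t)$ set
\[
\cT(\vf):=\Phi(\vf)\,A_t(\theta)\,\mathsf E(\theta)\,e^{\im tN_\infty}.
\]
Since $A_{t+1}(\theta)=A_t(\theta+\xi)A(\theta)$, identity \eqref{eq:section} shows that $(\theta,t+1)$ and $(\theta+\xi,t)$ give the same value. So $\cT$ is well defined on $\T^2$, and it is unitary. It satisfies (ii), because each factor has the corresponding properties for bounded $t$.

By \eqref{eq:nf}, for every $\theta$ and $f$ the function
\[
\cT(\theta+\xi t,2\pi t)e^{-\im tN_\infty}f=\Phi(\theta+\xi t,2\pi t)A_t(\theta)\mathsf E(\theta)f
\]
solves $\im\dot u=\lambda(H_0+V(\theta+\xi t,2\pi t))u$. Every $\vf\in\T^2$ lies on one of these orbits. Returning to the original time gives \eqref{floquet}. Finally, we take the union of the good parameters over a sequence $\gamma\to0$. \qed

\appendix

\section{Technical results}

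The Gaussian perturbation in the first lemma is borrowed from \'Sniady's regularization of the Brown measure \cite{Sni}. We denote singular values by $s_1\ge s_2\ge\cdots$.

\begin{lem}\label{lem:jensen}
Let $W$ and $\mathsf C$ be $D\times D$ matrices with $\|\mathsf C\|\le1$. Then
\[
\int_{\mathbb S}\sum_{i=1}^D\log^+\frac{s_i((z-W)^{-1})}{3D^2}\,dz\le\|W-\mathsf C\|_1+1 .
\]
\end{lem}

\begin{proof}
Let $W'$ be any matrix, with eigenvalues $\lambda_i$. Jensen's formula and the inequalities of Weyl and Ky Fan give
\[
0\le\int\log|\det(z-W')|\,dz=\sum_i\log^+|\lambda_i|\le\sum_i(s_i(W')-1)_+\le\|W'-\mathsf C\|_1 .
\]
Let $\Xi$ have independent standard complex Gaussian entries, so that $\mathbb E\|\Xi\|_1\le D^2$. Use the upper bound for $W'=W+D^{-2}\Xi$ and the lower bound for $W'=W$. We get
\[
\int\mathbb E\log\big|\det\big(1-D^{-2}\Xi(z-W)^{-1}\big)\big|\,dz\le\|W-\mathsf C\|_1+1 .
\]

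By unitary invariance of $\Xi$, we may replace $(z-W)^{-1}$ by the diagonal matrix of its singular values $s_i$. The determinant is then affine in each entry of $\Xi$. The coefficient of $\Xi_{11}\cdots\Xi_{kk}$ is $\pm\prod_{i\le k}(s_i/D^2)$.

For a standard complex Gaussian $g$, rotation invariance and $\mathbb E\log|g|>-1$ give
\[
\mathbb E\log|c_0+c_1g|\ge\max\{\log|c_0|,\ \log|c_1|-1\}.
\]
Applying this to one entry at a time, the expectation above is at least $\sum_{i\le k}\log(s_i/3D^2)$ for every $k\ge0$. Maximize over $k$.
\end{proof}

The next fact is classical; see Voiculescu \cite{Voi}. We include its short proof.

\begin{lem}\label{lem:singular}
Let $U$ be unitary with purely singular spectrum, and let $B$ be bounded. If $U^*BU-B$ is of trace class, its trace is zero.
\end{lem}

\begin{proof}
Decomposing the space into cyclic reducing subspaces and compressing $B$ to each of them, we may assume that $U$ is multiplication by $z$ on $L^2(\nu)$, with $\nu$ singular. Choose finitely many disjoint arcs, of total length at most $\epsilon$, that carry all but $\epsilon$ of the mass of $\nu$. Let $P_\epsilon$ be the orthogonal projection onto the span of their indicator functions.

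Then $P_\epsilon\to{\rm Id}$ strongly, as one checks on continuous functions. Each arc contributes at most a constant times its length to $\|UP_\epsilon U^*-P_\epsilon\|_1$, so this norm is $O(\epsilon)$. Hence
\[
\Tr(U^*BU-B)=\lim_{\epsilon\to0}\Tr\big(P_\epsilon(U^*BU-B)\big)=\lim_{\epsilon\to0}\Tr\big((UP_\epsilon U^*-P_\epsilon)B\big)=0 .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:monotone}
Let $W(s)$ be a Lipschitz family of $D\times D$ unitary matrices on an interval $I$. Assume that $1\le\pm\im W^*W'\le\Gamma$ almost everywhere, with a fixed sign. Then, for $0<\delta<1$,
\[
|\{s\in I:\dist(1,\spec W(s))\le\delta\}|\le C\delta D(1+\Gamma|I|),
\]
where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Reversing $s$ if necessary, assume the sign is $+$. Take a smooth $f\ge0$ on $\mathbb S$ with $f\ge1$ on $\{|z-1|\le\delta\}$ and with mean $\bar f\le C\delta$. Choose $F$ with $\frac{d}{d\phi}F(e^{-\im\phi})=f(e^{-\im\phi})-\bar f$ and $|F|\le C\delta$. Almost everywhere,
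\[
\frac{d}{ds}\Tr F(W)=\Tr\big((f(W)-\bar f)\,\im W^*W'\big)\ge\Tr f(W)-\bar fD\Gamma .
\]
Integrate over $I$, and note that $\Tr f(W)\ge1$ on the set in question.
\end{proof}

\end{document}
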